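# Edge-Weighted Online Stochastic Matching: The Optimal Ratio with Free Disposal, and 0.7 Without

Claude

*Autonomous unpublished manuscript*

## Abstract

We study edge-weighted online bipartite matching with i.i.d. arrivals from a known distribution. With free disposal (the Display Ads problem), we show that the optimal competitive ratio is exactly $1-e^{1-e}\approx0.8206$ and attain it in polynomial time. The best previous ratio was $0.706$. Even for unweighted graphs, the optimal ratio was previously attained only in exponential time.

Without disposal, we give a polynomial-time $0.7$-competitive algorithm. The best previous ratio was $0.662$, and no algorithm exceeds $0.703$. Up to an arbitrarily small loss, both algorithms need only samples from the distribution.

## 1. Introduction

Noiry, Perchet and Sentenac [1], motivated by advertising, analysed Greedy on sparse random graphs with capacities. They asked which input distributions favour online algorithms, and left weighted graphs aside. We address the general question behind such studies: how much of the offline optimum can an efficient online algorithm guarantee for every arrival distribution and all edge weights?

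### Model

There is a finite set $I$ of types and a set $J$ of $m$ offline vertices. The weights are $w_{ij}\ge0$, with weight zero for a missing edge. Vertices of type $i$ arrive during $[0,1]$ as a Poisson process of known rate $\lambda_i>0$, independently across types. Put $\Lambda=\sum_i\lambda_i$. Each arrival must immediately be assigned to an offline vertex or rejected.

- **Without disposal**, each offline vertex may receive at most one arrival.
- **With free disposal** [2], an offline vertex may receive several arrivals, and earns the largest of their weights.

Let $\mathrm{OPT}$ be the expected maximum weight of a matching in the realized graph. An algorithm is *$c$-competitive* if its expected reward is at least $c\cdot\mathrm{OPT}$ on every instance.

For unweighted or vertex-weighted graphs, where $w_{ij}\in\{0,w_j\}$, the two versions coincide: it suffices to keep the first assignment of positive weight to each vertex.

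### Previous results

Let $\Gamma=1-e^{1-e}$.

| Problem | Best previous polynomial-time ratio | Upper bound | This paper |
|---|---|---|---|
| Unweighted or vertex-weighted | 0.716 [4] | $\Gamma$ [5] | $\Gamma$ |
| Edge-weighted, free disposal | 0.706 [4] | $\Gamma$ [5] | $\Gamma$ |
| Edge-weighted, no disposal | 0.662 [9] | 0.703 [4] | $0.7$ |

Feldman, Mehta, Mirrokni and Muthukrishnan [3] first beat $1-1/e$ for unweighted graphs. Later improvements culminated in the results of Huang, Shu and Yan [4]. Chierichetti, Giacchini, Panconesi and Vattani [5] proved the upper bound $\Gamma$.

For edge weights without disposal, Yan [7] first beat $1-1/e$ with general rates. This was improved to $0.650$ [8] and then $0.662$ [9]. For the special case of integral rates, $0.705$ is known [10].

Recently Dütting, Feldman and Molina [6] attained $\Gamma$ for unweighted graphs with an exponential-time policy. Their guarantee holds vertex by vertex, so it also covers vertex weights. They obtain neither a polynomial-time implementation nor a competitive guarantee for edge weights. Teng and Yang [11] showed that computing the value of the best online policy is APX-hard.

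### New results

**Theorem 1.** With free disposal, there is a $\Gamma$-competitive algorithm that solves at most $\Lambda+6m$ transportation problems on $I\times J$ in expectation. By [5], this ratio is optimal.

**Theorem 2.** Without disposal, there is a $0.7$-competitive algorithm that solves at most $\Lambda+2m$ transportation problems on $I\times J$ in expectation.

We count real arithmetic, evaluation of fixed instance-independent functions, and sampling from explicit one-dimensional laws as elementary operations. Both algorithms then run in expected polynomial time.

Section 5 extends the theorems to capacities, to distributions accessible only through samples, and to exactly $n$ i.i.d. arrivals. The last extension loses at most $n^{-1/2}$ in the ratio.

### Ideas and credit

We start from an identity of [6]: $\mathrm{OPT}$ is unchanged if arrival counts are replaced by their means and unit capacities by independent $\mathrm{Exp}(1)$ capacities. We include a short proof by linear programming bases, so our algorithmic results are self-contained.

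The main new idea is to let these capacities evolve as a *stationary* process driven by the algorithm's own assignments. The algorithm then assigns weight at rate exactly $\mathrm{OPT}$. The chance that an assignment is later superseded depends only on its time, so the weights drop out of the analysis.

For Theorem 2, we decompose the flow into a vertex according to the capacity level at which it appears, and collect the same fraction at every level. The second phase of that algorithm uses posterior sampling, as in [6, 12]. Activating different parts of a fractional solution at different times goes back to [7].

## 2. The transportation problem

For $a\in\mathbb R_+^I$ and $b\in\mathbb R_+^J$, let $F(a,b)$ be the maximum of $\sum_{ij}w_{ij}y_{ij}$ subject to
$$
\sum_j y_{ij}+\ell_i=a_i,\qquad \sum_i y_{ij}+r_j=b_j,\qquad y,\ell,r\ge0. \tag{1}
$$
If $N_i\sim\mathrm{Poisson}(\lambda_i)$ are the arrival counts, integrality gives $\mathrm{OPT}=\mathbb E\,F(N,\mathbf 1)$.

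Add a root $o$, and view $y_{ij}$, $\ell_i$, $r_j$ as flows on the arcs $i\to j$, $i\to o$, $o\to j$. The bases of (1) are the spanning trees of this graph. A tree is *feasible* for $(a,b)$ if its basic solution is nonnegative.

**Tie-breaking.** Number the pairs $ij$. Obtain $\tilde w$ from $w$ by adding $\varepsilon2^{-k}$ to the $k$-th weight. For small enough $\varepsilon>0$, two properties hold:

- The signed sum of $\tilde w$ around every cycle is nonzero. Hence the $\tilde w$-optimum of (1) is always unique.
- Every tree that is dual feasible for $\tilde w$ is dual feasible for $w$. Hence the $\tilde w$-optimum is also $w$-optimal.

Call a tree *good* if it is dual feasible for $\tilde w$. For every $(a,b)$, some good tree is feasible. Let $(\alpha^T,p^T)$ be the dual solution of a good tree $T$ under $w$. Then
$$
F(a,b)=\alpha^T\!\cdot a+p^T\!\cdot b\quad\text{whenever $T$ is feasible for }(a,b). \tag{2}
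$$

Write $Y_{ij}(z)$ and $r_j(z)$ for the $\tilde w$-optimal solution at $(a,b)=(\lambda,z)$. Thus
$$
\sum_jY_{ij}(z)\le\lambda_i,\qquad \sum_iY_{ij}(z)+r_j(z)=z_j. \tag{3}
$$
Let $Z=(Z_j)_{j\in J}$ have independent $\mathrm{Exp}(1)$ coordinates, and define $x_{ij}=\mathbb E\,Y_{ij}(Z)$.

**Lemma 3** (Poisson–exponential duality [6])**.** $\ \sum_{ij}w_{ij}x_{ij}=\mathbb E\,F(\lambda,Z)=\mathrm{OPT}$.

*Proof.* The first equality holds by definition. For the second, we show that the optimal tree has the same law in the two problems.

Fix a spanning tree $T$, rooted at $o$. Let $k_i$ be the number of children of type $i$. Call $i$ *top* if its parent is $o$, and *inner* otherwise. Define the event
$$
E_T=\{N_i=k_i\text{ for every inner }i,\ \ N_i\ge k_i\text{ for every top }i\}.
$$

*Step 1: $T$ is feasible for $(\lambda,Z)$ with probability $\Pr(E_T)$.* This volume computation is in the spirit of Postnikov's formulas for sums of simplices [13].

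Let $\xi_j$ be the flow on the edge between $j$ and its parent. The edge between a type $i$ and its parent carries
$$
f_i=\lambda_i-\sum_{j\text{ child of }i}\xi_j,
\qquad\text{and}\qquad
Z_j=\xi_j+\sum_{i\text{ child of }j}f_i .
$$
The affine map $\xi\mapsto Z$ is triangular with unit diagonal, so it preserves volume. Feasibility means $\xi\ge0$ and $f\ge0$, which implies $Z\ge0$. Moreover,
$$
\sum_jZ_j=\sum_{i\text{ inner}}\lambda_i+\sum_{i\text{ top}}\ \sum_{j\text{ child of }i}\xi_j+\sum_{j\text{ child of }o}\xi_j .
$$
Therefore the integral of $e^{-\sum_jZ_j}$ over the feasible $\xi$ factorizes:

- An offline child of $o$ contributes $1$.
- An inner type contributes $e^{-\lambda_i}$ times the simplex volume $\lambda_i^{k_i}/k_i!$. This is $\Pr(N_i=k_i)$.
- A top type contributes the probability that $k_i$ independent exponentials sum to at most $\lambda_i$. This is $\Pr(N_i\ge k_i)$.

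The product is $\Pr(E_T)$. Note also that, almost surely, if $T$ is feasible then all its flows are positive.

*Step 2: with $\delta=1/(|I|+1)$, the tree $T$ is feasible for $(N+\delta\mathbf 1,\mathbf 1)$ exactly on $E_T$.*

Let $n_v$ count the types in the subtree of a node $v$, including $v$ itself if it is a type. Then $\delta n_v<1$. If all types strictly below a node satisfy $N_i=k_i$, the flow on the edge above that node is
$$
\xi_j=1-\delta n_j\qquad\text{or}\qquad f_i=N_i-k_i+\delta n_i, \tag{4}
$$
according to whether it is an offline vertex or a type. So on $E_T$ all tree flows are positive.

Conversely, suppose $T$ is feasible and argue upward from the leaves. The condition $f_i\ge0$ forces $N_i\ge k_i$. If $i$ is inner, its parent has capacity $1$. Then $f_i\le1$, which forces $N_i=k_i$ because $\delta n_i>0$.

*Step 3: comparison.* In each of the two problems, almost surely exactly one good tree is feasible. Indeed, one exists, and by positivity it is the support of the unique $\tilde w$-optimum.

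Let $T$ be good and suppose $E_T$ occurs. Setting $\delta=0$ in (4) shows that $T$ is feasible for $(N,\mathbf 1)$, with every $\xi_j=1$. It is also feasible for $(N+e_i,\mathbf 1)$, where $e_i$ is a unit vector: along the path from $i$ to $o$, each $f$ rises by $1$ and each $\xi$ falls from $1$ to $0$. By (2),
$$
F(N+e_i,\mathbf 1)-F(N,\mathbf 1)=\alpha_i^T\quad\text{on }E_T .
$$

Now replace $\lambda$ by $s\lambda$, for $0<s\le1$, and write $\Pr_s$ and $\mathbb E_s$ for the resulting Poisson law. Then
$$
\frac{d}{ds}\mathbb E_sF(N,\mathbf 1)
=\sum_i\lambda_i\,\mathbb E_s\big[F(N+e_i,\mathbf 1)-F(N,\mathbf 1)\big]
=\sum_{T\text{ good}}\Pr\nolimits_s(E_T)\ \alpha^T\!\cdot\lambda .
$$
A tree with positive flows stays feasible under small changes of $s$. So, by Step 1 and (2), the last sum equals $\mathbb E\,\partial_sF(s\lambda,Z)$.

The map $s\mapsto F(s\lambda,Z)$ is Lipschitz uniformly in $Z$, and both optima vanish at $s=0$. Integrating over $s\in[0,1]$ proves the lemma. ∎

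The next lemma is needed only for Theorem 2.

**Lemma 4.** With the other capacities fixed, $Y_{ij}(z)$ is nondecreasing and $1$-Lipschitz in $z_j$.

*Proof.* Raise $z_j$ by $\Delta>0$, and let $y,y'$ be the optimal flows before and after. Decompose $y'-y$ into cycles and simple $o$–$j$ paths, each agreeing in sign with $y'-y$ on its arcs. The paths have total value $\Delta$.

Suppose a cycle $C$ occurs. For small $\epsilon>0$, the flows $y+\epsilon C$ and $y'-\epsilon C$ are feasible for their respective problems. Uniqueness of the two optima gives both $\tilde w(C)<0$ and $\tilde w(C)>0$, a contradiction.

So only paths occur. Every arc at $j$ points into $j$. A simple path ending at $j$ uses exactly one of these arcs, in the forward direction. Hence $0\le y'_{ij}-y_{ij}\le\Delta$. ∎

## 3. Free disposal: proof of Theorem 1

**Algorithm 1.** Maintain a virtual capacity $Z_j(t)$ for each offline vertex.

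1. Draw the $Z_j(0)$ independently from $\mathrm{Exp}(1)$.
2. Between resets, let each capacity grow according to $Z_j'=1+Z_j$.
3. When type $i$ arrives at time $t$, assign it to $j$ with probability $Y_{ij}(Z(t-))/\lambda_i$, and reject it with the remaining probability. If it is assigned to $j$, reset $Z_j$ to $0$.
4. In addition, reset $Z_j$ to $0$ at rate $r_j(Z(t-))$, without making an assignment.

Step 3 is valid by (3). For step 4, note that $Z_j(t)\le M_j:=e(1+Z_j(0))$ on $[0,1]$. Give $j$ a Poisson clock of rate $M_j$, and at each ring reset it with probability $r_j/M_j$. The expected total number of rings is $2em<6m$. Each ring and each arrival requires one transportation problem.

**The coordinates are independent.** Given the entire past, vertex $j$ is reset at rate
$$
\sum_i\lambda_i\,\frac{Y_{ij}(Z(t-))}{\lambda_i}+r_j(Z(t-))=Z_j(t-). \tag{5}
$$
This rate depends only on its own coordinate, and no two vertices are reset simultaneously. Hence the processes $Z_j(\cdot)$ are independent copies of one Markov process.

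**The process is stationary.** At time $s$ after a reset, if no further reset has occurred, the capacity is $e^s-1$. By (5), the resets of $j$ form a renewal process whose gaps have survival function
$$
S(s)=\exp\Big(-\int_0^s(e^v-1)\,dv\Big)=e^s\,e^{1-e^s}=-\frac{d}{ds}\,e^{1-e^s}. \tag{6}
$$
In particular, the mean gap is $\int_0^\infty S=1$.

The age of this renewal process is $\ln(1+Z_j(t))$. Initially,
$$
\Pr\big(\ln(1+Z_j(0))>s\big)=\Pr\big(Z_j(0)>e^s-1\big)=e^{1-e^s}.
$$
So the initial age has density $S$. This is the equilibrium age density of a renewal process, namely the survival function divided by the mean gap [14, Ch. V]. The process is therefore stationary: **at every time $t$, the vector $Z(t)$ has independent $\mathrm{Exp}(1)$ coordinates.**

**The reward.** By stationarity, type $i$ is assigned to $j$ at expected rate $\mathbb E\,Y_{ij}(Z(t))=x_{ij}$ at every time.

Call an assignment to $j$ at time $t$ *final* if $j$ is not reset during $(t,1]$. The assignment itself resets $j$. So, conditionally on everything up to and including that assignment, it is final with probability $S(1-t)$. By (6), the expected number of final assignments of type $i$ to $j$ is
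$$
x_{ij}\int_0^1S(1-t)\,dt=(1-e^{1-e})\,x_{ij}.
$$

Each vertex has at most one final assignment, and earns at least its weight. By Lemma 3, the expected reward is at least $\Gamma\sum_{ij}w_{ij}x_{ij}=\Gamma\cdot\mathrm{OPT}$. ∎

## 4. No disposal: proof of Theorem 2

The algorithm uses one schedule for all instances. In it, $u(t)$ will be the probability that a vertex is still open, and $\zeta(t)$ will cap its capacity during the first phase.

**Lemma 5.** There are continuous functions $u:[0,1]\to[0.3,1]$ and $\zeta:[0,0.3)\to[0,\infty)$, with $u(0)=1$, $u(0.3)<1$ and $u(1)=0.3$, such that $u'(t)=-\eta(t)u(t)$ for $t\ne0.3$, where
$$
\eta(t)=\begin{cases}1-e^{-\zeta(t)},&t<0.3,\\ 1-\ln u(t),&t\ge0.3,\end{cases}
$$
and such that, for every $z>0$,
$$
\int_0^{0.3}u(t)\,\mathbf 1\{z<\zeta(t)\}\,dt+\int_{0.3}^1\min\{1,e^zu(t)\}\,dt=0.7. \tag{7}
$$

We prove the lemma in Section 4.2. Put $h(t)=-\ln u(t)$, and set $\zeta(t)=\infty$ for $t\ge0.3$.

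### 4.1 The algorithm

All vertices start *open*. Given the open set at time $t$, define a product law $\nu_t$ on capacity vectors:

- For $t<0.3$, every $Z_j$ is $\mathrm{Exp}(1)$.
- For $t\ge0.3$, $Z_j$ is $\mathrm{Exp}(1)$ conditioned on $Z_j>h(t)$ if $j$ is open, and on $Z_j\le h(t)$ if $j$ is closed.

Let $X_j=\min\{Z_j,\zeta(t)\}$, and let $Z^{(j)}$ be $Z$ with its $j$-th coordinate replaced by $X_j$. In both phases,
$$
\mathbb E_{\nu_t}X_j=\eta(t)\qquad\text{for every open }j. \tag{8}
$$

**Algorithm 2.**

1. When type $i$ arrives at time $t$, draw a fresh $Z\sim\nu_t$. Select at most one vertex, choosing $j$ with probability $Y_{ij}(Z^{(j)})/\lambda_i$. If an open vertex is selected, match it to the arrival and close it. Otherwise reject the arrival.
2. In addition, close each open vertex $j$ at rate $\mathbb E_{\nu_t}r_j(Z^{(j)})$, without matching it.

By Lemma 4, $Y_{ij}(Z^{(j)})\le Y_{ij}(Z)$. So the probabilities in step 1 sum to at most one.

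Step 2 does not require computing the expectation. Give each open $j$ a clock of rate $\eta(t)$. At a ring, draw $Z$ from $\nu_t$ reweighted by $X_j/\eta(t)$, which changes the law of only one coordinate. Then close $j$ with probability $r_j(Z^{(j)})/X_j$. The expected total number of rings is at most $m\int_0^1\eta=m\ln(10/3)<2m$.

**Independence.** By (3) and (8), given the entire past, an open vertex $j$ closes at rate
$$
\mathbb E_{\nu_t}\Big[\sum_iY_{ij}(Z^{(j)})+r_j(Z^{(j)})\Big]=\eta(t).
$$
This rate is deterministic, and no two vertices close simultaneously. Hence at time $t$ the vertices are open independently, each with probability $u(t)=e^{-h(t)}$.

Consequently, for $t\ge0.3$, the vector drawn in step 1 has, unconditionally, independent $\mathrm{Exp}(1)$ coordinates. Moreover, $j$ is open exactly when $Z_j>h(t)$.

**The reward.** Fix $i$ and $j$. Let $g(z)$ be the expectation of $Y_{ij}$ when $j$ has capacity $z$ and the other capacities are independent $\mathrm{Exp}(1)$ variables. Then $g(0)=0$, and $g$ is Lipschitz by Lemma 4. Thus
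$$
x_{ij}=\int_0^\infty e^{-z}g'(z)\,dz .
$$

At a time $t<0.3$, type $i$ is matched to $j$ at expected rate
$$
u(t)\,\mathbb E\,g\big(\min\{Z_j,\zeta(t)\}\big)=\int_0^\infty e^{-z}g'(z)\;u(t)\,\mathbf 1\{z<\zeta(t)\}\,dz .
$$
At a time $t\ge0.3$, the expected rate is
$$
\mathbb E\big[g(Z_j)\,\mathbf 1\{Z_j>h(t)\}\big]=\int_0^\infty e^{-z}g'(z)\,\min\{1,e^zu(t)\}\,dz .
$$

Integrating over $t$ and applying (7), the expected number of matches of type $i$ to $j$ is exactly $0.7\,x_{ij}$. By Lemma 3, the expected reward is $0.7\cdot\mathrm{OPT}$. ∎

### 4.2 Proof of Lemma 5

**The second phase.** Put $c=0.7$, and define
$$
\theta=\big(1+\ln\tfrac{10}{3}\big)e^{-c}=1.09446\ldots,\qquad q(s)=\exp(1-\theta e^s)\quad(0\le s\le c).
$$
Then $q'=-q(1-\ln q)$ and $q(c)=0.3$. Write $q_0=q(0)=0.90986\ldots$, and set $u(0.3+s)=q(s)$.

With $v=e^{-z}$, the second integral in (7) equals $c-D(v)$, where
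$$
D(v)=\int_0^c\Big(1-\frac{q(s)}v\Big)^+ds .
$$
The first phase must supply this deficit. The function $D$ is continuous, zero on $(0,0.3]$, and strictly increasing on $[0.3,1]$. Since $\int_0^1\min\{1,q/v\}\,dv=q(1-\ln q)=-q'$, we have
$$
\int_0^1D(v)\,dv=c-(q_0-0.3)=1-q_0 .
$$

**The first phase.** Put $d=D(1)$. For $\sigma\in[0,d]$, let $v(\sigma)\in[0.3,1]$ solve $D(v(\sigma))=\sigma$, and define
$$
G(\sigma)=\int_0^1(D(v)-\sigma)^+\,dv .
$$
Then $G$ is convex, $G(0)=1-q_0$, $G(d)=0$, and $G'(\sigma)=-(1-v(\sigma))$. We show below that
$$
L:=\int_0^d\frac{d\sigma}{1-G(\sigma)}<0.3. \tag{9}
$$

Given (9), set $u=1$ and $\zeta=0$ on $[0,\,0.3-L]$. On $[0.3-L,\,0.3)$, define $\sigma(t)$, $u(t)$ and $\zeta(t)$ by
$$
0.3-t=\int_0^{\sigma(t)}\frac{d\sigma}{1-G(\sigma)},\qquad u(t)=1-G(\sigma(t)),\qquad \zeta(t)=-\ln v(\sigma(t)).
$$
On this interval $u$ falls continuously from $1$ to $q_0$. Also $\sigma'=-u$, so $u'=-(1-e^{-\zeta})u$. The first integral in (7) equals
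$$
\int_0^d\mathbf 1\{v(\sigma)<e^{-z}\}\,d\sigma=D(e^{-z}),
$$
as required. It remains to prove (9).

**Reduction to two integrals.** Let
$$
A=\int_0^cq(s)\,ds,\qquad B=\int_0^cs\,q(s)\,ds,\qquad Q=\int_0^dG=\frac12\int_0^1D^2 .
$$
Then $d=c-A$. For $0<a\le b\le1$,
$$
\int_0^1\Big(1-\frac av\Big)^+\Big(1-\frac bv\Big)^+dv=(1-b+b\ln b)+a(1-b+\ln b).
$$
Apply this with $b=q(s)$ and $a=q(s')$ for $s<s'$. With $R(s)=\int_s^cq$, it gives
$$
Q=\int_0^c\Big[(c-s)\big(1+q'(s)\big)+R(s)\big(2-q(s)-\theta e^s\big)\Big]ds .
$$
Integration by parts over $[0,c]$ yields
$$
\int(c-s)q'=A-cq_0,\qquad \int R=B,\qquad \int Rq=\tfrac12A^2,\qquad \int R\,\theta e^s=q_0-0.3-\theta A .
$$
Hence
$$
Q=0.545-1.7\,q_0+(1+\theta)A-\tfrac12A^2+2B. \tag{10}
$$

Since $G$ lies above its tangent at $\sigma$, we have $G(\sigma)^2\le-2G'(\sigma)\int_\sigma^dG$. Integrating by parts gives $\int G^2\le2G(0)Q-2\int G^2$, that is, $\int G^2\le\frac23(1-q_0)Q$. Because $1/(1-G)\le1+G+G^2/q_0$, we obtain
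$$
L\le d+\Big(1+\frac{2(1-q_0)}{3q_0}\Big)Q\le0.7-A+1.067\,Q. \tag{11}
$$

**Bounding $A$ and $B$.** To six decimal places:

| $s$ | 0 | 0.175 | 0.35 | 0.525 | 0.7 |
|---|---|---|---|---|---|
| $q(s)$ | 0.909864 | 0.738029 | 0.575156 | 0.427355 | 0.300000 |

Simpson's rule on these points gives $0.409600$ for $A$ and $0.118223$ for $B$, up to rounding errors below $10^{-6}$.

To bound the error of the rule, put $x=\theta e^s\in[1,2.21]$. Then
$$
|q'''|=|x^3-3x^2+x|\,q\le2.1,\qquad |q''''|=|x^4-6x^3+7x^2-x|\,q\le9 .
$$
It follows that $|(sq)''''|=|sq''''+4q'''|\le15$. The error of Simpson's rule is at most $0.7\cdot0.175^4/180<3.7\cdot10^{-6}$ times the bound on the fourth derivative. Therefore
$$
0.40956<A<0.40964,\qquad B<0.11828 .
$$

The right side of (10) increases with $A$ in this range. Using $q_0>0.90986$ and $\theta<1.09447$, we get $Q<0.0089$. By (11),
$$
L<0.29044+1.067\cdot0.0089<0.29994 .
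$$
This proves (9), and with it Lemma 5. ∎

## 5. Extensions

In this section, $c$ is $\Gamma$ with free disposal and $0.7$ without.

**Capacities.** Suppose vertex $j$ may accept $b_j$ arrivals, or, with free disposal, earns its $b_j$ largest weights. Replace it by $b_j$ copies of capacity one. The offline optimum is unchanged, so both theorems apply with $m=\sum_jb_j$.

For the remaining extensions, let the arrivals have i.i.d. weight vectors from any distribution on $\mathbb R_+^m$ with finite mean. Let $V(k)$ be the expected optimum with $k$ arrivals. Then $V$ is nondecreasing. Deleting a uniformly random arrival shows that $V(k)/k$ is nonincreasing.

**Corollary 6 (sample access).** Suppose the algorithm knows the total rate $\Lambda$ and can sample from the distribution. For every integer $K\ge1$, it can attain the ratio $c\,(1-\Lambda/(2K))$ using $K$ samples per transportation problem.

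*Proof.* Whenever a transportation problem is needed, form a fresh pool of $K$ vectors and treat them as $K$ types of rate $\Lambda/K$. At a clock ring, use $K$ samples. At an arrival, use $K-1$ samples and insert the arrival at a uniformly random position.

In both cases the pool is i.i.d. and independent of the past. Given the pool, the arrival is uniform among its members. So every rate in Sections 3 and 4 is replaced by its average over a pool. The total reset and closing rates do not depend on the pool, and are unchanged. The expected reward is therefore at least $c\,\mathbb E[\mathrm{OPT}_{\rm pool}]$.

The pool instance has $N\sim\mathrm{Poisson}(\Lambda)$ arrivals. Let $N'$ be the number of distinct pool members among them. Their weight vectors are i.i.d., and $\mathbb E[N'\mid N]\ge N-\binom N2/K$. Using $V(N')\ge(N'/N)V(N)$ for $N\ge1$, we get
$$
\mathbb E[\mathrm{OPT}_{\rm pool}]\ge\mathbb E\,V(N')\ge\mathbb E\,V(N)-\frac{\mathbb E[(N-1)V(N)]}{2K}.
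$$
Finally, $\mathbb E[(N-1)V(N)]\le\mathbb E[N\,V(N-1)]=\Lambda\,\mathbb E\,V(N)$. ∎

**Corollary 7 (exactly $n$ arrivals).** With exactly $n$ i.i.d. arrivals, the guarantees above hold with an additive loss of at most $n^{-1/2}$ in the ratio.

*Proof.* Simulate the times of a Poisson process of rate $n$, and let $N$ be their number. If $N\le n$, use the first $N$ real arrivals. If $N>n$, put the real arrivals in a uniformly random set of $n$ slots, and fill the other slots with samples. Run the Poisson algorithm, carrying out only the assignments of real arrivals.

We have $\mathbb E(N-n)^+=\mathbb E(n-N)^+\le\sqrt n/2$. So the Poisson benchmark satisfies
$$
\mathbb E\,V(N)\ge V(n)\,\mathbb E\min\{1,N/n\}\ge\Big(1-\frac1{2\sqrt n}\Big)V(n).
$$
Given $N$, the choice of real slots is independent of the simulated run. The expected reward lost to simulated arrivals is therefore at most
$$
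\mathbb E\big[V(N)(1-n/N)\,\mathbf 1\{N>n\}\big]\le\frac{V(n)}n\,\mathbb E(N-n)^+\le\frac{V(n)}{2\sqrt n}.
$$
Adding the two losses proves the claim. ∎

This reduction applies to any algorithm. It therefore also transfers the upper bound of [5], proved for $n\to\infty$, to the Poisson model.

The two corollaries give efficient algorithms for every samplable random graph model in which arrivals draw their weighted neighbourhoods i.i.d., even with exponentially many types and an arbitrary online degree distribution. They do not cover configuration models with prescribed offline degrees, as in [1], because the arrivals there are dependent.

The exact ratio without disposal remains open. By Theorem 2 and [4], it lies between $0.700$ and $0.703$.
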